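\documentclass[11pt,reqno]{amsart}

\title[An algebraic combination theorem]{An algebraic combination theorem for Anosov groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,enumerate}
\usepackage[linktocpage,colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
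\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
The Klein--Maskit combination theorems for Anosov subgroups rest on ping-pong sets, which are usually produced by passing to finite-index subgroups of the factors. We prove a combination theorem in which ping-pong is replaced by a condition from invariant theory and the factors are left unchanged. It applies to hyperbolic groups acting on trees and, more generally, on CAT(0) cube complexes. It determines exactly which doubles along infinite subgroups are Anosov, and it contains as a special case the theorem that cubulated hyperbolic groups are Anosov.
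\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Klein's combination theorem and its extensions by Maskit \cite{Maskit} recognize the group generated by two Kleinian groups as their amalgam, provided that they play ping-pong on the sphere at infinity. In higher rank, the part of convex-cocompact groups is taken by the Anosov subgroups of Labourie \cite{Labourie} and Guichard--Wienhard \cite{GW}. Combination theorems for these were proved by Dey--Kapovich--Leeb \cite{DKL} and Dey--Kapovich \cite{DK1} for free products, by Dey--Kapovich \cite{DK2} for amalgamated free products and HNN extensions, and by Danciger--Gu\'eritaud--Kassel \cite{DGK} in convex projective geometry.

Such theorems concern given subgroups of a given Lie group. Behind them lies a more basic question: \emph{when does an abstract amalgam of Anosov groups admit an Anosov representation?} Hyperbolicity is not enough, since hyperbolic amalgams of superrigid lattices can be nonlinear \cite{CST,TT}. Positive answers have mostly been virtual. Following Baker--Cooper \cite{BC}, one replaces the factors by finite-index subgroups so deep that ping-pong sets appear. In this way \cite{DGK} and Dey--Tsouvalas \cite{DT} show that certain doubles $\G'\star_H\G'$ are Anosov, where $\G'<\G$ has finite index. But $\G'\star_H\G'$ usually has infinite index in $\G\star_H\G$, and the difference seemed serious. Douba--Tsouvalas \cite{DoT} proposed certain doubles of quaternionic hyperbolic manifolds as candidates for linear hyperbolic groups that embed discretely in no connected Lie group.

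A second source of Anosov groups is the theorem of Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ}: every hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is Anosov. This does not reach groups with infinite Kazhdan subgroups.

In this article we prove one theorem that covers both situations. Its input is a linear representation which is Anosov on the vertex groups, but which may have a huge kernel and need not be discrete. Its output is an Anosov representation of the whole group, in a larger dimension.

The strategy is to bend by reflections, as in Vinberg's theory \cite{Vinberg}. Invariant polynomials, squared, provide vectors that are fixed by the edge groups and pair positively with the limit sets. A representation with finite image then corrects finitely many inner products between these vectors. This correction takes the place of passing to deep subgroups of the factors. Reflections in the corrected vectors contract a system of convex cones, which gives the Anosov property. Finally, the hypothesis survives the bending, so that the construction can be iterated along a hierarchy in the sense of Wise \cite{Wise}. Deforming amalgams by elements centralizing the edge group is classical \cite{Shalen}, and a fixed vector and covector are used in \cite{DoT} to prove linearity of doubles. Our separability hypothesis is modeled on the work of Haglund--Wise \cite{HW}.

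\subsection{Main results}
All vector spaces are real and finite-dimensional, unless stated otherwise. A representation $\rho\colon\G\to\GL(V)$ of a finitely generated group, with $\dim V\ge2$, is \emph{$1$-Anosov} if the ratio $\sigma_1/\sigma_2$ of the two largest singular values of $\rho(\g)$ grows exponentially in the word length $|\g|$. We call $\G$ \emph{Anosov} if it has such a representation. Equivalently, $\G$ is hyperbolic and has an Anosov representation into some semisimple Lie group; see \cite{KLP,BPS,GW}. A $1$-Anosov representation has limit maps $\xi\colon\partial\G\to\mathbf P(V)$ and $\xi^*\colon\partial\G\to\mathbf P(V^*)$. We combine them into the rank one endomorphism
\[
N_z=\xi(z)\otimes\xi^*(z)\in\End(V),\qquad z\in\partial\G,
\]
which is defined up to scale.

\begin{definition}\label{def:alg}
Let $H$ and $\D$ be quasiconvex subgroups of a hyperbolic group $\G$, and let $\rho\colon\G\to\GL(V)$ be $1$-Anosov on $\D$. An \emph{$H$-invariant} is a homogeneous polynomial of positive degree on $\End(V)$ which is invariant under conjugation by $\rho(H)$. We say that $H$ is \emph{$\rho$-algebraic along $\D$} if, for every $z\in\partial\D\setminus\partial H$, some $H$-invariant does not vanish at $N_z$.
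\end{definition}

All $H$-invariants vanish at $N_z$ when $z\in\partial\D\cap\partial H$. So the condition says that $\partial H$ is cut out of the limit set of $\D$ by invariants. It is automatic for $H<\D$ if $\rho(H)$ is cocompact in a reductive algebraic group, or if $H$ is virtually cyclic (Lemma~\ref{lem:criteria}).

Our first result concerns graphs of groups. As in \cite{DK2}, a subgroup $H<\D$ is \emph{weakly malnormal} if $H\cap gHg^{-1}$ is finite for all $g\in\D\setminus H$.

\begin{maintheorem}[Graphs of groups]\label{thm:graph}
Let $\G$ be a hyperbolic group that splits as a finite graph of groups with quasiconvex edge groups. Suppose that $\rho\colon\G\to\GL(V)$ is a representation and that the following conditions hold:
\begin{enumerate}[(i)]
\item $\rho$ is $1$-Anosov on each vertex group.
\item Each edge group is $\rho$-algebraic along the adjacent vertex groups.
\item The edge groups are separable in $\G$.
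\end{enumerate}
Then $\G$ is Anosov.

Moreover, (iii) follows from (i) and (ii) if every edge group is either infinite and weakly malnormal in the adjacent vertex groups, or virtually cyclic (possibly finite) with $\rho$ faithful on the adjacent vertex groups.
\end{maintheorem}

We deduce this from a theorem on cube complexes. Let $\G$ act on a CAT(0) cube complex. We say that \emph{hyperplanes are separable} if for any distinct hyperplanes $w,w'$ there is a finite-index subgroup $\G'<\G$ such that $w\notin\G'w'$ and, if $w$ and $w'$ are disjoint, no hyperplane in $\G'w'$ crosses $w$. Stabilizers are denoted by subscripts.

\begin{maintheorem}[Cube complexes]\label{thm:cube}
Let a hyperbolic group $\G$ act on a CAT(0) cube complex $X$ with finitely many orbits of cubes, without inversions in hyperplanes, and with quasiconvex vertex and hyperplane stabilizers. Suppose that $\rho\colon\G\to\GL(V)$ is a representation and that the following conditions hold:
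\begin{enumerate}[(i)]
\item $\rho$ is $1$-Anosov on $\G_x$ for each vertex $x$.
\item $\G_w$ is $\rho$-algebraic along $\G_x$ for each hyperplane $w$ adjacent to $x$.
\item Hyperplanes are separable.
\end{enumerate}
Then $\G$ is Anosov.
\end{maintheorem}

The action is not assumed to be proper. For doubles, algebraicity is also necessary, and we obtain a complete answer to the question above. The problem of deciding which doubles are Anosov was raised in \cite{TT} for cyclic subgroups and in \cite{DT} for quasiconvex ones.

\begin{maintheorem}[Doubles]\label{thm:double}
Let $H$ be an infinite subgroup of a hyperbolic group $\G$. The double $\G\star_H\G$ is Anosov if and only if $H$ is quasiconvex, weakly malnormal, and $\rho$-algebraic along $\G$ for some $1$-Anosov representation $\rho$ of $\G$.
\end{maintheorem}

For superrigid vertex groups, linearity turns out to be the only obstruction. Amalgams of such lattices were suggested in \cite{DT,DoT} as a source of linear hyperbolic groups that are not Anosov.

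\begin{maintheorem}[Superrigid lattices]\label{thm:lattice}
Let $\G$ be a hyperbolic group that splits as a finite graph of groups. Suppose that each vertex group is a torsion-free uniform lattice in some $\Sp(n,1)$, $n\ge2$, or in $\mathrm F_4^{-20}$, and that the edge groups are nontrivial, quasiconvex, and malnormal in the adjacent vertex groups. Then $\G$ is Anosov if and only if it is linear over $\C$.
\end{maintheorem}

\begin{remark}
Condition (i) of Theorem~\ref{thm:graph} is satisfied by any $1$-Anosov representation of $\G$. Theorem~\ref{thm:double} shows that (ii) cannot be dropped, although we do not claim that it is necessary for every graph of groups. Our results do not supersede those of \cite{DK2}: we do not control the dimension of the Anosov representation, and it is not a deformation of $\rho$.
\end{remark}

\begin{remark}\label{rem:faithful}
Anosov representations have finite kernel. If $\rho$ is faithful on vertex stabilizers, then the representation produced by Theorems~\ref{thm:graph} and~\ref{thm:cube} can be made faithful. Indeed, its kernel fixes a vertex, and so injects into a finite quotient of the residually finite group $\rho(\G)$. One adds the regular representation of that quotient. This preserves the Anosov property, because our representations have determinant $\pm1$.
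\end{remark}

\subsection{Illustrative examples}\label{sec:examples}

Let $M$ be a closed negatively curved locally symmetric manifold, and let $S\subset M$ be a closed, connected, embedded, totally geodesic submanifold of positive dimension. Then $\pi_1S$ is quasiconvex and malnormal in $\pi_1M$. It is cocompact in the stabilizer of a lift of $S$, which is a reductive algebraic subgroup of the isometry group. The isometry group has a linear representation which is $1$-Anosov on $\pi_1M$. Thus Lemma~\ref{lem:criteria} and Theorem~\ref{thm:double} give the following, with no assumption on the collar of $S$.

\begin{corollary}
The double $\pi_1M\star_{\pi_1S}\pi_1M$ is Anosov.
\end{corollary}

In particular, the candidates proposed in \cite{DoT} do embed discretely.

Next, Lemma~\ref{lem:criteria}, Theorem~\ref{thm:graph} and Remark~\ref{rem:faithful} give a local-to-global principle which applies, for instance, to JSJ decompositions.

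\begin{corollary}
Let $\G$ be a hyperbolic group that splits as a finite graph of groups with virtually cyclic edge groups. Then $\G$ has a faithful $1$-Anosov representation if and only if it has a representation which is faithful and $1$-Anosov on each vertex group.
\end{corollary}

Finally, suppose that a hyperbolic group acts properly and cocompactly on a CAT(0) cube complex. After subdividing, there are no inversions. Conditions (i) and (ii) of Theorem~\ref{thm:cube} are vacuous for the trivial representation. By \cite{Agol,HW,Minasyan}, double cosets of quasiconvex subgroups are separable, and (iii) follows; see \S\ref{sec:cubes}. So we obtain a new proof of the theorem of \cite{DFWZ}. Examples with both crossing hyperplanes and infinite vertex stabilizers appear in \S\ref{sec:coxeter}.

\subsection*{Organization of the paper}
Sections \ref{sec:groups} and \ref{sec:anosov} collect the preliminaries. We prove Theorem~\ref{thm:cube} in \S\ref{sec:cubeproof} and Theorem~\ref{thm:graph} in \S\ref{sec:graphproof}. The applications, including Theorems~\ref{thm:double} and~\ref{thm:lattice}, are in \S\ref{sec:applications}.

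\section{Preliminaries on hyperbolic groups and cube complexes}\label{sec:groups}

\subsection{Quasiconvex subgroups}
We use the following facts about quasiconvex subgroups $H,H'$ of a hyperbolic group $\G$.

\begin{enumerate}[(Q1)]
\item $H\cap H'$ is quasiconvex and $\partial(H\cap H')=\partial H\cap\partial H'$. The elements $\g$ for which $H\cap\g H\g^{-1}$ is infinite form finitely many double cosets of $H$. See \cite{GMRS}.
\item If $s_k\to z\in\partial\G$ and each $s_k$ is a shortest element of $Hs_k$, then $z\notin\partial H$. See \cite[\S2.5]{DK2}.
\item If $\G$ acts cocompactly on a tree with quasiconvex edge stabilizers, then the vertex stabilizers are quasiconvex. See \cite[\S1]{Bowditch}.
\end{enumerate}

The next lemma is also well known; compare \cite[\S1]{Bowditch} and \cite[\S2.7]{DK2}.

\begin{lemma}\label{lem:ends}
Let a hyperbolic group $\D$ act cocompactly on a tree $\T$ with quasiconvex edge stabilizers, and fix a vertex $v_0$. Suppose that $z\in\partial\D$ does not lie in the boundary of any vertex stabilizer. Then there is an end of $\T$ such that $g_k\to z$ whenever $g_kv_0$ converges to this end.
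\end{lemma}

\begin{proof}
Let $F$ be the union of the segments $[v_0,sv_0]$, where $s$ runs over a finite symmetric generating set. For a vertex or edge $c$ of $\T$, put $Z_c=\{g\in\D: c\subset gF\}$. This is a finite union of right cosets of $\D_c$, and $\g Z_c=Z_{\g c}$. If $c\subset[gv_0,g'v_0]$, then every path from $g$ to $g'$ in the Cayley graph meets $Z_c$.

The sets $Z_e$, for $e$ an edge, are uniformly quasiconvex, and $Z_ev_0$ stays uniformly close to $e$. Suppose that $e$ separates $v_0$ from both $gv_0$ and $g'v_0$. It follows that the image in $\T$ of a geodesic $[g,g']$ stays uniformly close to the half-tree beyond $e$. Hence $[g,g']$ is far from $1$ if $e$ is far from $v_0$. Thus, for each end, all sequences $(g_k)$ with $g_kv_0$ converging to that end have one and the same limit in $\partial\D$.

Now take any sequence $g_k\to z$. After extraction, either $g_kv_0$ converges to an end, and we are done, or some vertex $v$ lies on $[g_kv_0,g_lv_0]$ for all $k\ne l$. In the second case the geodesics $[g_k,g_l]$ meet $Z_v$ in points converging to $z$. Then $z\in\partial\D_v$, contrary to the assumption.
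\end{proof}

\subsection{Cube complexes}\label{sec:cubes}
Two distinct hyperplanes of a CAT(0) cube complex either cross or are disjoint. A hyperplane $w$ is \emph{adjacent} to a set of vertices if some edge dual to $w$ has an endpoint in that set. The vertices adjacent to $w$ form a convex set, and a hyperplane separating two of them equals or crosses $w$. Finitely many pairwise intersecting convex sets of vertices have a common vertex (the Helly property). Two edges at a vertex that are dual to crossing hyperplanes span a square.

Suppose that $\G$ acts cocompactly, and that $\G_w\G_{w'}$ is separable whenever $w$ and $w'$ are equal or cross. Then hyperplanes are separable. Indeed, $\{\g:\g w'=w\}$ and $\{\g:\g w'\text{ crosses }w\}$ are finite unions of translates of such double cosets, so they are closed in the profinite topology. For a tree, the condition is just the separability of the edge stabilizers.

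\subsection{Congruence quotients}\label{sec:congruence}
Let a finitely generated group act linearly on a vector space with a chosen basis. The matrix entries, together with any finitely many further numbers, generate a finitely generated subring $R\subset\R$. Each nonzero element of $R$ lies outside some maximal ideal $\mathfrak m$, and $R/\mathfrak m$ is finite. The elements that act trivially modulo $\mathfrak m$ form a normal subgroup of finite index.

\section{Preliminaries on Anosov representations}\label{sec:anosov}

\subsection{Limit maps}
Let $\rho\colon\D\to\GL(V)$ be $1$-Anosov. We identify points of projective space with spanning vectors. The limit maps are continuous and equivariant, and $\xi^*(z)(\xi(z'))\ne0$ if and only if $z\ne z'$. If $g_k\to z$ and $g_k^{-1}\to z'$, then
\begin{equation}\label{eq:dyn}
\frac{\rho(g_k)}{\|\rho(g_k)\|}\ \text{ accumulates only at nonzero multiples of }\ \xi(z)\otimes\xi^*(z').
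\end{equation}
See \cite{BPS,GGKW}. By \eqref{eq:dyn}, the limit maps of a quasiconvex subgroup are obtained by restriction. Also, $\xi^*(z)=\ip{\xi(z)}{\cdot}$ if $\rho$ preserves a nondegenerate symmetric bilinear form.

Duals and tensor products of $1$-Anosov representations are $1$-Anosov. This applies to the action by conjugation on $\End(V)$, whose norm grows exponentially. For this action the accumulation points in \eqref{eq:dyn} are nonzero multiples of
\begin{equation}\label{eq:ad}
M\longmapsto\tr(N_{z'}M)\,N_z .
\end{equation}
Note that $\tr(N_zN_{z'})\ne0$ for $z\ne z'$. Taking $g_k\in H$ in \eqref{eq:ad}, we see that $H$-invariants vanish at $N_z$ for $z\in\partial H$, whenever $H<\D$ is quasiconvex.

\begin{lemma}\label{lem:index}
A group with an Anosov subgroup of finite index is Anosov.
\end{lemma}

\begin{proof}
We may assume that the subgroup is normal. Apply tensor induction to a $1$-Anosov representation of it. The restriction of the result to the subgroup is a tensor product of $1$-Anosov representations, so the result is $1$-Anosov.
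\end{proof}

Let $\lambda_1\ge\lambda_2\ge\cdots$ denote the moduli of the eigenvalues, and let $|\g|_\infty=\lim|\g^k|/k$.

\begin{theorem}[Kassel--Potrie {\cite[Proposition 1.2]{KP}}]\label{thm:KP}
A representation $\rho$ of a hyperbolic group is $1$-Anosov if and only if there are $c,c'>0$ such that $\log\frac{\lambda_1}{\lambda_2}(\rho(\g))\ge c|\g|_\infty-c'$ for all $\g$.
\end{theorem}

\subsection{Convex cones}\label{sec:birkhoff}
A \emph{proper cone} is a closed convex cone with nonempty interior that contains no line. The interior of its projectivization carries the Hilbert metric. By Birkhoff's theorem \cite{Birkhoff}, a linear isomorphism that maps one proper cone into another, with image of Hilbert diameter $D$, is $\tanh(D/4)$-Lipschitz.

Suppose that $A$ maps the nonzero vectors of a proper cone into its interior and is $\theta$-Lipschitz, with $\theta<1$. Then $\lambda_2(A)/\lambda_1(A)\le\theta$, because this ratio is the spectral radius of the derivative of $A$ at its fixed point in the projectivized cone.

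\subsection{Algebraic subgroups}

\begin{lemma}\label{lem:criteria}
Let $\rho\colon\D\to\GL(V)$ be $1$-Anosov and let $H<\D$ be quasiconvex. Then $H$ is $\rho$-algebraic along $\D$ in each of the following cases:
\begin{enumerate}[(i)]
\item $H$ is virtually cyclic, possibly finite.
\item A finite-index subgroup of $\rho(H)$ is cocompact in the group $L$ of real points of a reductive algebraic subgroup of $\GL(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $H$ by a normal subgroup $H'$ of finite index. Indeed, if an $H'$-invariant does not vanish at $N_z$, then neither does some elementary symmetric function of its finitely many $H$-translates.

(i) The case of the trivial group is clear. If $H=\langle h\rangle$ has fixed points $z_\pm$, then $M\mapsto\tr(N_{z_+}M)\tr(N_{z_-}M)$ is an $H$-invariant. It does not vanish at $N_z$ for $z\neq z_\pm$.

(ii) Let $z\notin\partial H$. By \eqref{eq:ad}, the norm of $\rho(h)N_z\rho(h)^{-1}$ tends to infinity as $h\to\infty$ in $H$. So the closure of the $L$-orbit of $N_z$ does not contain $0$. For real reductive algebraic groups, this implies that some invariant homogeneous polynomial of positive degree does not vanish at $N_z$; see \cite{Birkes,RS}.
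\end{proof}

\section{Proof of Theorem \ref{thm:cube}}\label{sec:cubeproof}

Throughout this section we assume the hypotheses of Theorem~\ref{thm:cube}, and $|\cdot|$ denotes a fixed word length on $\G$.

\subsection{The hierarchy}
Consider the pairs of distinct hyperplanes in a common orbit that cross or have infinite common stabilizer. By cocompactness and (Q1), they form finitely many $\G$-orbits. Since hyperplanes are separable, there is a normal subgroup $\G'$ of finite index such that no such pair lies in one $\G'$-orbit. The hypotheses pass to $\G'$. By Lemma~\ref{lem:index}, we may therefore assume the following:
\begin{equation}\label{eq:colors}
\begin{array}{l}
\text{distinct hyperplanes in the same orbit are disjoint,}\\
\text{and their stabilizers have finite intersection.}
\end{array}
\end{equation}
Number the orbits of hyperplanes $1,\dots,\ell$, and call these numbers \emph{colors}.

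For $0\le j\le\ell$, a \emph{$j$-piece} is a maximal set of vertices no two of which are separated by a hyperplane of color $>j$. The $j$-pieces are convex and partition the vertex set. Hence the stabilizer $\G_Y$ of a piece $Y$ has finitely many orbits of edges with an endpoint in $Y$. The $0$-pieces are single vertices, and there is only one $\ell$-piece.

Let $Y$ be a $j$-piece, with $j\ge1$. By \eqref{eq:colors}, the hyperplanes of color $j$ that cut $Y$ are the edges of a tree $\T_Y$, whose vertices are the $(j-1)$-pieces in $Y$. The group $\G_Y$ acts cocompactly on $\T_Y$. The stabilizer of a vertex $v$ is $\G_v$, and the stabilizer of an edge $e$ at $v$ is $\G_Y\cap\G_e=\G_v\cap\G_e$. By (Q1), (Q3) and descending induction on $j$, the stabilizers of all pieces are quasiconvex.

\begin{definition}
A representation $\rho$ of $\G$ is \emph{$j$-good} if, for each $j$-piece $Y$, it is $1$-Anosov on $\G_Y$, and $\G_w$ is $\rho$-algebraic along $\G_Y$ for each hyperplane $w$ of color $>j$ adjacent to $Y$.
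\end{definition}

The representation in Theorem~\ref{thm:cube} is $0$-good, and an $\ell$-good representation is $1$-Anosov on $\G$. So the theorem follows from the next result.

\begin{proposition}\label{prop:step}
If $\G$ has a $(j-1)$-good representation, then it has a $j$-good one which preserves a nondegenerate symmetric bilinear form.
\end{proposition}

The rest of the section proves this proposition. Fix a $(j-1)$-good representation $\rho\colon\G\to\GL(V)$. We call the $(j-1)$-pieces \emph{chambers}, the hyperplanes of color $\ge j$ \emph{walls}, and those of color $j$ \emph{mirrors}.

\subsection{Positive vectors}
We first replace $\rho$ by a representation with good positivity properties. Its action is written $x\mapsto\g x$, and $\|\g\|$ is the operator norm for a fixed Euclidean norm.

\begin{lemma}\label{lem:vectors}
There is a representation of $\G$ on a space $E=W\oplus U$, preserving both summands and a nondegenerate symmetric bilinear form for which they are orthogonal, with the following properties:
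\begin{enumerate}[(i)]
\item $\G$ acts on $U$ through a finite group and fixes a vector $\omega\in U$ with $\ip\omega\omega=-1$. It preserves a proper cone $K\subset W$ with $\ip KK\ge0$.
\item The representation is $1$-Anosov on $\G_v$ for each chamber $v$. The limit line at $z\in\partial\G_v$ is spanned by a unit vector $n(z)\in K$, and $\ip{n(z)}{n(z')}>0$ for distinct $z,z'\in\partial\G_v$. If $(s_k)$ lies in a fixed coset $\G_vs$, with $s_k\to z$ and $s_k^{-1}\to z'$, then $s_k/\|s_k\|$ accumulates only at positive multiples of $x\mapsto\ip{n(z')}x\,n(z)$.
\item There is an equivariant family of vectors $b_w\in K+(U\setminus\{0\})$, indexed by the walls and orthogonal to $\omega$. If $w$ is adjacent to a chamber $v$ and $z\in\partial\G_v\setminus\partial\G_w$, then $\ip{b_w}{n(z)}>0$.
\item $\ip{b_w}{b_{w'}}=0$ if $w$ and $w'$ are equal or cross, and $\ip{b_w}{b_{w'}}\ge1$ if they are disjoint and adjacent to a common chamber.
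\end{enumerate}
\end{lemma}

By (Q1) and \eqref{eq:dyn}, $n(z)$ does not depend on the chamber $v$ with $z\in\partial\G_v$.

\begin{proof}
\emph{The space $W$.} Choose representatives for the orbits of walls. For each representative $w$, finitely many $\G_w$-invariants generate the ideal generated by all of them. After raising these to powers, we obtain $\G_w$-invariants $p_{w,1},p_{w,2},\dots$, all of a degree $m$ independent of $w$, with the same common zeros as the set of all $\G_w$-invariants.

The trace form induces an invariant nondegenerate form on $W_1=\End(V)^{\otimes m}$. Through it we regard $p_{w,i}$ as a symmetric tensor fixed by $\G_w$, so that $p_{w,i}(M)=\ip{p_{w,i}}{M^{\otimes m}}$. Put $W=\Sym^2W_1$, with the form $\ip{x\otimes x}{y\otimes y}=\ip xy^2$. Let $K$ be the convex cone generated by the tensors $x\otimes x$, and put
\[
a_w=\sum_i p_{w,i}\otimes p_{w,i}\in K .
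\]
Extend the family $(a_w)$ equivariantly to all walls.

Let $n(z)$ be the unit vector in the direction of $N_z^{\otimes2m}$. Then (ii) holds on $W$ by \eqref{eq:ad}; the multiples are positive because they are squares. Up to a positive factor, $\ip{a_w}{n(z)}$ is a sum of squares of values of the invariants at $N_z$. Since $\rho$ is $(j-1)$-good,
\begin{equation}\label{eq:apos}
\ip{a_w}{n(z)}>0\quad\text{if $w$ is adjacent to $v$ and $z\in\partial\G_v\setminus\partial\G_w$.}
\end{equation}

\emph{Short pairs.} Say that two walls \emph{meet} if they are equal or cross. There are finitely many orbits of such pairs, so $\ip{a_w}{a_{w'}}$ takes only finitely many values on them. Let $B\ge0$ bound these values. Call a pair $(w,w')$ \emph{short} if $w$ and $w'$ are disjoint, are adjacent to a common chamber, and satisfy $\ip{a_w}{a_{w'}}<B+1$.

There are only finitely many orbits of short pairs. Otherwise we find walls $w,w'$ adjacent to a chamber $v$, and a divergent sequence $g_k\in\G_v$, such that each $(w,g_kw')$ is short and $g_k$ is shortest in $(\G_v\cap\G_w)g_k(\G_v\cap\G_{w'})$. After extraction, (Q1) and (Q2) give $g_k\to z\notin\partial\G_w$ and $g_k^{-1}\to z'\notin\partial\G_{w'}$. By (ii) and \eqref{eq:apos}, $\ip{a_w}{g_ka_{w'}}/\|g_k\|$ is then bounded below by a positive constant. This is absurd, as $\|g_k\|\to\infty$.

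\emph{The space $U$.} Apply \S\ref{sec:congruence} to the action on $W$, including in $R$ the coefficients of the form and the coordinates of the $a_w$. Choose $\mathfrak m$ so that the finitely many values above remain distinct modulo $\mathfrak m$. Let $\G''$ be a normal subgroup of finite index that acts trivially modulo $\mathfrak m$. Since hyperplanes are separable, we may also arrange that, for every short pair $(w,w')$, no wall in $\G''w'$ meets $w$.

Let $F$ be the finite set of $\G''$-orbits $[w]$ of walls. Define $\kappa\colon F\times F\to\R$ by
\[
\kappa([w],[w'])=-\ip{a_w}{a_{w'}}\quad\text{if $w$ and $w'$ meet,}
\]
and by $\kappa=1$ on pairs of orbits which have no representatives that meet. This is well defined by the choice of $\mathfrak m$. It is symmetric and $\G$-invariant, $\kappa\ge-B$, and $\kappa=1$ on short pairs.

Let $U=\R^F\oplus\R^F\oplus\R\omega$, with the permutation action and the nondegenerate form
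\[
\begin{pmatrix}\kappa&I\\ I&0\end{pmatrix}\oplus(-1).
\]
Let $u_{[w]}$ be the standard basis of the first summand, and put $b_w=a_w+u_{[w]}$. Then
\[
\ip{b_w}{b_{w'}}=\ip{a_w}{a_{w'}}+\kappa([w],[w']),
\]
and (iv) follows, since $\ip{a_w}{a_{w'}}\ge0$. Property (iii) follows from \eqref{eq:apos}. Adding $U$ does not affect (ii), because the norms of elements of $\G_v$ on $W$ grow exponentially.
\end{proof}

We take the Euclidean norm on $U$ to be $\G$-invariant, and write $y=y_W+y_U$ for $y\in E$.

\subsection{Bending}
Let $T\ge4$ be a parameter. For a mirror $w$, put
\[
\hat b_w=b_w+\sqrt{2/T}\,\omega,\qquad r_w(x)=x+T\ip{\hat b_w}{x}\,\hat b_w .
\]
For the other walls put $\hat b_w=b_w$. For a mirror we have $\ip{\hat b_w}{\hat b_w}=-2/T$, so $r_w$ is an orthogonal reflection. Moreover, $\g r_w\g^{-1}=r_{\g w}$.

For chambers $v$ and $v'$, let $\tau(v,v')=r_{w_1}\cdots r_{w_k}$, where $w_1,\dots,w_k$ are the mirrors separating $v$ from $v'$, listed in order from $v$. Mirrors are pairwise disjoint and $r_w^2=1$. Therefore
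\[
\tau(v,v')\tau(v',v'')=\tau(v,v''),\qquad \g\,\tau(v,v')\g^{-1}=\tau(\g v,\g v').
\]
It follows that
\[
\rho_v(\g)=\tau(v,\g v)\,\g
\]
defines an orthogonal representation of $\G$ on $E$. On $\G_v$ it agrees with the original action, and $\rho_v=\tau(v,v')\,\rho_{v'}\,\tau(v,v')^{-1}$.

We show that these conjugate representations are $j$-good when $T$ is large. There are finitely many orbits of $j$-pieces, so it suffices to treat one piece $Y$. Write $\D=\G_Y$, $\T=\T_Y$, and $\D_e=\D\cap\G_e$ for an edge $e$ of $\T$.

\subsection{The Anosov property}
Let $\cE$ be a finite set of representatives for the $\D$-orbits of oriented edges of $\T$. For $\e,\e'\in\cE$, call $s\in\D$ a \emph{step from $\e$ to $\e'$} if $(\e,s\e')$ is an edge path without backtracking and $s$ is shortest in $\D_\e s\D_{\e'}$. All these steps lie in one right coset of $\G_v$, where $v$ is the terminal vertex of $\e$.

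Let $P_\e$ be the convex hull of $b_\e$ and the vectors $n(z)$, $z\in\partial\D_\e$. It is compact. It does not contain $0$, since $K$ is proper and $b_\e\notin W$. Let $P_\e^\delta$ denote its closed $\delta$-neighborhood.

\begin{lemma}\label{lem:transverse}
There are $\delta,c>0$, independent of $T$, such that for all $\e,\e'\in\cE$ we have $0\notin P^\delta_\e$ and
\[
\ip{x}{sy}\ge c\|s\|
\]
for all $x\in P_\e^\delta$, all $y\in P_{\e'}^\delta$, and all steps $s$ from $\e$ to $\e'$.
\end{lemma}

\begin{proof}
By compactness, it suffices to show that $\ip x{My}>0$ for $x\in P_\e$, $y\in P_{\e'}$, and $M$ in the closure of the set of normalized steps $s/\|s\|$. By convexity, we may assume that $x$ and $y$ are among the vectors generating $P_\e$ and $P_{\e'}$.

Suppose first that $M=s/\|s\|$. The mirrors $\e$ and $s\e'$ are distinct and adjacent to a common chamber. By \eqref{eq:colors} and (Q1), the boundaries of their stabilizers are disjoint. So the inequality follows from Lemma~\ref{lem:vectors}(ii)--(iv).

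Otherwise, $M$ is a limit along steps $s_k\to z$, $s_k^{-1}\to z'$. It is then a positive multiple of $\ip{n(z')}{\cdot}\,n(z)$. Here $z$ lies in the boundary of the stabilizer of the terminal vertex of $\e$, and $z\notin\partial\G_\e$ by (Q1) and (Q2). Similarly, $z'$ lies in the boundary of the stabilizer of the initial vertex of $\e'$, and $z'\notin\partial\G_{\e'}$. Hence $\ip x{n(z)}>0$ and $\ip{n(z')}y>0$.
\end{proof}

Let $Q_\e$ and $Q'_\e$ be the proper cones generated by $P_\e^\delta$ and $P_\e^{\delta/2}$, respectively. Let $D_\e$ be the closure of the set of vectors $sy/\|s\|$, where $s$ is a step from $\e$ to some $\e'$ and $y\in P^\delta_{\e'}$. The set $D_\e$ is compact and independent of $T$, and
\begin{equation}\label{eq:D}
\ip xd\ge c\quad\text{for all }x\in P_\e^\delta,\ d\in D_\e .
\end{equation}

\begin{lemma}\label{lem:contract}
For every sufficiently large $T$ there is $\mu>0$ with the following property. If $s$ is a step from $\e$ to $\e'$ and $h\in\D_\e$, then $A=r_\e hs$ maps $Q_{\e'}$ into $Q'_\e$. As a map $Q_{\e'}\to Q_\e$, it is $e^{-\mu(1+|h|+|s|)}$-Lipschitz for the Hilbert metrics.
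\end{lemma}

\begin{proof}
Let $h_k\to\infty$ in $\D_\e$ and $d_k\in D_\e$. By Lemma~\ref{lem:vectors}(ii) and \eqref{eq:D}, the vectors $h_kd_k/\|h_k\|$ accumulate only at positive multiples of vectors $n(z)$ with $z\in\partial\D_\e$. Hence there are $l_0,c_1>0$, independent of $T$, such that for all $h\in\D_\e$ and $d\in D_\e$,
\begin{equation}\label{eq:long}
\|hd\|\ge c_1\|h\|,\qquad\text{and}\qquad hd\in Q'_\e\ \text{ if }|h|\ge l_0 .
\end{equation}
Take $T$ so large that $\hat b_\e\in P_\e^{\delta/4}$. Since $h$ fixes $\hat b_\e$, we have
\begin{equation}\label{eq:reflect}
r_\e hd=hd+T\ip{\hat b_\e}{d}\,\hat b_\e,\qquad\text{where }\ip{\hat b_\e}d\ge c .
\end{equation}
If $|h|\ge l_0$, both terms lie in $Q'_\e$. If $|h|<l_0$, then $hd$ is bounded, so the sum lies in $Q'_\e$ once $T$ is large. This proves the first assertion.

Fix such a $T$. The projectivization of $Q'_\e$ is compact in the interior of that of $Q_\e$. By Birkhoff's theorem, the Lipschitz constant of $A$ is at most some $\theta<1$ independent of $h$ and $s$. Moreover, by \eqref{eq:long}, $\|Ay\|\ge c_1\|r_\e\|^{-1}\|h\|\|s\|$ for $y\in P_{\e'}^\delta$. So, for $y,y'\in P^\delta_{\e'}$,
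\[
\frac{\|Ay\wedge Ay'\|}{\|Ay\|\,\|Ay'\|}\le C\,\frac{\sigma_2}{\sigma_1}(h)\,\frac{\sigma_2}{\sigma_1}(s)\le C'e^{-\mu'(|h|+|s|)} ,
\]
with constants depending on $T$. The last inequality holds because $h$ and $s$ lie in finitely many cosets of chamber stabilizers. On $Q'_\e$, the Hilbert metric of $Q_\e$ is comparable to the angular metric. So Birkhoff's theorem also bounds the Lipschitz constant by $C''e^{-\mu'(|h|+|s|)}$. The two bounds together give the claim.
\end{proof}

We will use the following normal form. Let $(e_i)$ be a ray or a line in $\T$. There are $\e_i\in\cE$, $\g_i\in\D$, $h_i\in\D_{\e_i}$, and steps $s_i$ from $\e_i$ to $\e_{i+1}$, such that
\[
e_i=\g_i\e_i,\qquad\g_{i+1}=\g_ih_is_i .
\]
To see this, choose any $\g_i$ with $e_i=\g_i\e_i$. Write $\g_i^{-1}\g_{i+1}=h'_is_ih''_i$, with $s_i$ a step, $h'_i\in\D_{\e_i}$ and $h_i''\in\D_{\e_{i+1}}$. Then replace each $\g_{i+1}$ by $\g_{i+1}(h_i'')^{-1}$. If some $\g\in\D$ satisfies $\g e_i=e_{i+k}$ for all $i$, the choices can be made periodically, so that $\g_{i+k}=\g\g_i$. With $A_i=r_{\e_i}h_is_i$, equivariance of the reflections gives
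\begin{equation}\label{eq:normal}
r_{e_1}\cdots r_{e_k}\,\g_{k+1}=\g_1A_1\cdots A_k\qquad\text{for all }k .
\end{equation}

\begin{lemma}\label{lem:anosov}
For large $T$, the representations $\rho_v$ are $1$-Anosov on $\D$.
\end{lemma}

\begin{proof}
We verify the criterion of Theorem~\ref{thm:KP}. Since $\D$ is quasiconvex, we may use the word length of $\G$. Eigenvalues do not depend on $v$.

If $\g\in\D$ fixes a vertex $v$ of $\T$, then $\rho_v(\g)=\g$. The required gap follows from Lemma~\ref{lem:vectors}(ii), uniformly, as there are finitely many orbits of vertices.

Otherwise $\g$ translates an axis $(e_i)$ by some $k\ge1$. Let $v$ be the initial vertex of $e_1$. By \eqref{eq:normal},
\[
\rho_v(\g)=\g_1A_1\cdots A_k\g_1^{-1},\qquad\g=\g_1(h_1s_1\cdots h_ks_k)\g_1^{-1}.
\]
The product $A_1\cdots A_k$ maps $Q_{\e_1}$ into $Q'_{\e_1}$. By Lemma~\ref{lem:contract} and \S\ref{sec:birkhoff},
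\[
\log\frac{\lambda_1}{\lambda_2}(\rho_v(\g))\ge\mu\sum_{i=1}^k(1+|h_i|+|s_i|)\ge\mu|\g|_\infty .\qedhere
\]
\end{proof}

\subsection{Persistence of algebraicity}
It remains to treat the walls of color $>j$. Let $\xi_v\colon\partial\D\to\mathbf P(E)$ be the limit map of $\rho_v|_\D$. Then $\xi_v=\tau(v,v')\xi_{v'}$, and $\xi_v(z)=n(z)$ for $z\in\partial\G_v$.

Choose $C_1$, independent of $T\ge4$, such that all walls $w$ satisfy
\[
\|(\hat b_w)_U\|\le C_1,\qquad|\ip{\hat b_w}u|\le C_1\|u\|\quad\text{for }u\in U .
\]
Choose $L\ge4C_1$ such that $\|d_U\|<cL$ for all $d\in D_\e$ and $\e\in\cE$. Call $y\in E$ \emph{admissible for} a wall $w$ if
\[
y_W\in K\qquad\text{and}\qquad\ip{\hat b_w}y>\|y_U\|/L .
\]
From now on we also assume that $T>4(C_1L+1)$.

\begin{lemma}\label{lem:admissible}
Let $e$ be a mirror and $w$ a wall, disjoint from each other and adjacent to a common chamber. If $y$ is admissible for $e$, then $r_ey$ is admissible for $w$.
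\end{lemma}

\begin{proof}
Put $t=\ip{\hat b_e}y>0$. Then $r_ey=y+Tt\,\hat b_e$ has its $W$-component in $K$, and $\|y_U\|<Lt$. We have $\ip{\hat b_w}{\hat b_e}\ge1-2/T\ge1/2$. Since $\ip KK\ge0$, we also have $\ip{\hat b_w}y\ge-C_1\|y_U\|$. Therefore
\[
\ip{\hat b_w}{r_ey}\ge\Bigl(\frac T2-C_1L\Bigr)t>\Bigl(\frac T4+1\Bigr)t\ge\frac{(L+TC_1)t}{L}\ge\frac{\|(r_ey)_U\|}L .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:persist}
Let $w$ be a wall of color $>j$ adjacent to $Y$. Then $\G_w$ is $\rho_v$-algebraic along $\D$.
\end{lemma}

\begin{proof}
The chambers in $Y$ adjacent to $w$ span a subtree $\cS\subset\T$, by convexity. The group $\D\cap\G_w$ has finitely many orbits of vertices in $\cS$. Let $e$ be an edge of $\T$ with an endpoint $v\in\cS$, and suppose that the mirror $e$ crosses $w$. By the Helly property, some vertex of $v$ is adjacent to both $e$ and $w$. The two dual edges there span a square, so the other endpoint of $e$ also lies in $\cS$. Thus \emph{an edge of $\T$ that leaves $\cS$ is disjoint from $w$}.

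Let $v\in\cS$ and $\g\in\G_w$. Both $v$ and $\g v$ are adjacent to $w$, so all mirrors separating them cross $w$. By Lemma~\ref{lem:vectors}(iv), their reflections fix $b_w$. Hence $\rho_v(\G_w)$ fixes $b_w$, and $M\mapsto\ip{Mb_w}{b_w}$ is a $\G_w$-invariant for $\rho_v$. Its value at $N_z$ is $\ip{b_w}{\xi_v(z)}^2$. As the representations $\rho_v$ are conjugate, it suffices to find, for each $z\in\partial\D\setminus\partial\G_w$, some $v\in\cS$ with
\begin{equation}\label{eq:goal}
\ip{b_w}{\xi_v(z)}\ne0 .
\end{equation}

\emph{Case 1. Suppose that $z\in\partial\G_v$ for some $v\in\cS$.} Then \eqref{eq:goal} holds by Lemma~\ref{lem:vectors}(iii).

\emph{Case 2. Suppose that $z\in\partial\G_u$ for some vertex $u$ of $\T$, but not for any vertex of $\cS$.} Choose $u$ closest to $\cS$, and let $e_1,\dots,e_k$ be the shortest path from $\cS$ to $u$, starting at $v$. By minimality $z\notin\partial\D_{e_k}$, and so $z\notin\partial\G_{e_k}$. Thus $n(z)$ is admissible for $e_k$. Applying Lemma~\ref{lem:admissible} $k$ times, we see that $\xi_v(z)=r_{e_1}\cdots r_{e_k}n(z)$ is admissible for $w$. This gives \eqref{eq:goal}.

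\emph{Case 3. Suppose that $z$ is not in the boundary of any vertex stabilizer of $\T$.} Consider the end given by Lemma~\ref{lem:ends}. It is not an end of $\cS$, since otherwise $z$ would be a limit of elements of $\D\cap\G_w$. So it is represented by a ray $e_1,e_2,\dots$ which starts at some $v\in\cS$ and leaves $\cS$ at once.

Put this ray in normal form. Pass to indices $k$ for which $\e_{k+1}$ is a fixed $\e\in\cE$, with initial vertex $u$. Then $\g_{k+1}\to z$ by Lemma~\ref{lem:ends}, and \eqref{eq:normal} gives
\[
\rho_v(\g_{k+1})\,\tau(v,u)=\tau(v,\g_{k+1}u)\,\g_{k+1}=\g_1A_1\cdots A_k .
\]
By \eqref{eq:dyn}, after extraction, the line spanned by $\g_1A_1\cdots A_k\,y$ converges to $\xi_v(z)$ for all $y$ outside a hyperplane. The set $Q_\e\cap(K+U)$ has nonempty interior, because $b_\e$ is an interior point of $Q_\e$ lying in $K+U$. So we may choose $y$ in this set.

By Lemma~\ref{lem:contract} and \eqref{eq:reflect}, each $A_i$ maps $Q_{\e_{i+1}}\cap(K+U)$ into $Q_{\e_i}\cap(K+U)$. After rescaling and extraction, the vectors $A_2\cdots A_ky$ therefore converge to some $y'\in P^\delta_{\e_2}\cap(K+U)$. Hence
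\[
\xi_v(z)=r_{e_1}\g_1h_1d,\qquad\text{where } d=s_1y'/\|s_1\|\in D_{\e_1}\cap(K+U).
\]
By \eqref{eq:D} and the choice of $L$, the vector $d$ is admissible for $\e_1$. So $\g_1h_1d$ is admissible for $e_1$. By Lemma~\ref{lem:admissible}, $\xi_v(z)$ is admissible for $w$, and \eqref{eq:goal} follows.
\end{proof}

Lemmas~\ref{lem:anosov} and~\ref{lem:persist} prove Proposition~\ref{prop:step}, and with it Theorem~\ref{thm:cube}.\qed

\section{Proof of Theorem \ref{thm:graph}}\label{sec:graphproof}

The first assertion is Theorem~\ref{thm:cube} applied to the Bass--Serre tree $\T$; see (Q3) and \S\ref{sec:cubes}. It remains to prove separability under the additional assumptions.

\begin{lemma}\label{lem:local}
Let $e$ be an edge of $\T$ at a vertex $v$, and let $g\in\G_v\setminus\G_e$. Then $g\notin\G'\G_e$ for some normal subgroup $\G'<\G$ of finite index.
\end{lemma}

\begin{proof}
Suppose that $\G_e$ is infinite and weakly malnormal in $\G_v$, and pick $z\in\partial\G_e$. Then $gz\notin\partial\G_e$ by (Q1). So there is a $\G_e$-invariant $p$ with $p(N_{gz})\ne0$, whereas $p(N_z)=0$. Thus $p$ is fixed by $\G_e$ and not by $g$. Apply \S\ref{sec:congruence} to the action on polynomials of that degree.

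Suppose instead that $\G_e$ is virtually cyclic and $\rho$ is faithful on $\G_v$. Then $\rho(g)\notin\rho(\G_e)$, and $\rho(\G_e)$ is a finite union of cosets of a cyclic group without nontrivial unipotent elements. Such cyclic subgroups are separable in every finitely generated linear group in characteristic zero, by a theorem of Tsouvalas \cite{Tsouvalas}. The claim follows.
\end{proof}

Now let $e$ and $e'$ be distinct edges of $\T$, and consider the geodesic edge path from $e$ to $e'$. If an element preserves the bipartition of $\T$ and maps an edge to an adjacent one, then it fixes their common vertex. So, by Lemma~\ref{lem:local}, there is a subgroup $\G'$ of finite index in which consecutive edges of the path lie in different orbits. The path then immerses in the finite graph $\G'\backslash\T$. It lifts to an embedded path in some finite cover of this graph. Since $\G'$ surjects onto the fundamental group of $\G'\backslash\T$, this cover has the form $\G''\backslash\T$ with $\G''$ of finite index. Then $e'\notin\G''e$, and so the edge groups are separable.\qed

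\section{Applications}\label{sec:applications}

\subsection{Proof of Theorem \ref{thm:double}}
Write $D=\G_1\star_H\G_2$, where $\G_1$ and $\G_2$ are copies of $\G$. Both are retracts of $D$. So they are quasiconvex whenever $D$ is hyperbolic.

Suppose that $H$ has the three stated properties. Then $D$ is hyperbolic by the Bestvina--Feighn theorem \cite{BF}, and $H$ is quasiconvex in $D$. Theorem~\ref{thm:graph} applies to the composition of $\rho$ with the folding map $D\to\G$.

Conversely, let $\theta\colon D\to\GL(V)$ be $1$-Anosov, with limit maps $\xi,\xi^*$. Then $D$ is hyperbolic and $H=\G_1\cap\G_2$ is quasiconvex. Suppose that $g\in\G\setminus H$ and that $H\cap g^{-1}Hg$ is infinite. This group then contains an element $h$ of infinite order. Let $g_1,g_2$ be the two copies of $g$. The element $g_2^{-1}g_1$ commutes with $h$ and acts hyperbolically on the Bass--Serre tree, whereas $h$ is elliptic. So $D$ contains $\Z^2$, which is impossible. Hence $H$ is weakly malnormal.

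The restrictions $\theta_1,\theta_2$ of $\theta$ to the two factors are $1$-Anosov representations of $\G$ that agree on $H$. Let $\rho=\theta_1\otimes\theta_2^*$ be the action of $\G$ on $\End(V)$ given by
\[
\rho(\g)M=\theta_1(\g)\,M\,\theta_2(\g)^{-1}.
\]
It is $1$-Anosov. For $z\in\partial\G$, let $z_1,z_2\in\partial D$ be its two copies. By \eqref{eq:dyn}, the endomorphism $N_z$ of $\End(V)$ associated with $\rho$ is
\[
M\longmapsto\xi^*(z_1)\bigl(M\xi(z_2)\bigr)\;\xi(z_1)\otimes\xi^*(z_2).
\]
The group $\rho(H)$ fixes the identity $I\in\End(V)$ and preserves the trace. So $\Phi\mapsto\tr(\Phi(I))$ is an $H$-invariant. Its value at $N_z$ is
\[
\xi^*(z_1)(\xi(z_2))\cdot\xi^*(z_2)(\xi(z_1)),
\]
which is nonzero if $z_1\ne z_2$. By (Q1), $z_1=z_2$ only when $z\in\partial H$. Thus $H$ is $\rho$-algebraic along $\G$.\qed

\subsection{Proof of Theorem \ref{thm:lattice}}
We use the superrigidity and arithmeticity theorems of Corlette \cite{Corlette} and Gromov--Schoen \cite{GS} in the following form; see \cite{BL}. Let $\Lambda$ be a uniform lattice in $G=\Sp(n,1)$, $n\ge2$, or $G=\mathrm F_4^{-20}$. There is an anisotropic semisimple $\Q$-group $\mathbf G$ such that $\mathbf G(\R)$ is locally isomorphic to the product of $G$ with a compact group, and the following holds. Every complex representation of $\Lambda$ agrees with an algebraic representation of $\mathbf G$ on some finite-index subgroup, which is identified with an arithmetic subgroup of $\mathbf G$.

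The group $\G$ is torsion-free, so it is linear if it is Anosov. Conversely, let $\rho\colon\G\to\GL(d,\C)$ be faithful. For each vertex $v$ of the Bass--Serre tree, $\rho$ agrees on a finite-index subgroup $\G'_v<\G_v$ with an algebraic representation $\phi_v$ of the corresponding group $\mathbf G_v$.

Take $g\ne1$ in some $\G'_v$. Then $\rho(g)$ is semisimple of infinite order, and its eigenvalues are algebraic integers. By Kronecker's theorem, after composing $\rho$ with an automorphism of $\C$, we may assume that $\rho(g)$ has spectral radius $>1$. We now regard $\rho$ as a real representation.

Suppose that $\rho(\G_v)$ contains an element of spectral radius $>1$. Then the noncompact factor of $\mathbf G_v(\R)$ acts nontrivially. Let $k_v$ be the dimension of its highest restricted weight space. This factor has rank one, so the Cartan decomposition shows that $\sigma_{k_v}/\sigma_{k_v+1}$ grows exponentially on $\G_v$. Moreover, every nontrivial element of $\G_v$ has spectral radius $>1$, with exactly $k_v$ eigenvalues of maximal modulus. Adjacent vertex groups share a nontrivial element. Hence all this holds at every vertex, with a common value $k=k_v$. Therefore $\wedge^k\rho$ is $1$-Anosov on every vertex group.

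Let $e$ be an edge with endpoints $u$ and $v$, and put $H=\G'_u\cap\G'_v$, which has finite index in $\G_e$. Let $\mathbf M$ be the Zariski closure of the diagonal copy of $H$ in $\mathbf G_u\times\mathbf G_v$. It is an anisotropic $\Q$-group, hence reductive. The representations $\phi_u$ and $\phi_v$ agree on $\mathbf M$. So, if $(g,g')\in\mathbf M\cap(\G'_u\times\G'_v)$, then $\rho(g)=\rho(g')$, and faithfulness gives $g=g'\in H$. Thus $H$ is an arithmetic subgroup of $\mathbf M$, and it is cocompact in $\mathbf M(\R)$ by \cite{BHC}.

By Lemma~\ref{lem:criteria}(ii), $\G_e$ is $\wedge^k\rho$-algebraic along $\G_u$ and $\G_v$. Theorem~\ref{thm:graph} now shows that $\G$ is Anosov.\qed

\subsection{Extensions by Coxeter groups}\label{sec:coxeter}
We end with a family of examples in which hyperplanes cross and vertex stabilizers are infinite. For a simplicial graph $\cL$, let $C_\cL$ be the right-angled Coxeter group generated by its vertices, in which adjacent vertices commute.

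\begin{corollary}
Let $\Lambda$ be a residually finite Anosov group acting properly and cocompactly on a simplicial graph $\cL$. If $\G=C_\cL\rtimes\Lambda$ is hyperbolic, then it is Anosov.
\end{corollary}

\begin{proof}
The group $\G$ acts cocompactly on the Davis complex $X$ of $C_\cL$. The vertex stabilizers are the conjugates of $\Lambda$. They are retracts, hence quasiconvex. By \cite[Theorem A]{GM}, the hyperplane stabilizers are then quasiconvex too. Let $\rho$ be the projection $\G\to\Lambda$ followed by a $1$-Anosov representation. Each hyperplane is labeled by a vertex of $\cL$, so its stabilizer has finite image under $\rho$. An invariant positive definite quadratic form then verifies condition (ii) of Theorem~\ref{thm:cube}.

Any two hyperplanes both cut some translate of the Davis complex of a finite full subgraph $\cL_0\subset\cL$. Choose a normal subgroup $\Lambda'<\Lambda$ of finite index such that no two adjacent vertices lie in one orbit, and $\cL_0$ embeds as a full subgraph of the quotient simplicial graph $\cL'$. We obtain a homomorphism $C_\cL\rtimes\Lambda'\to C_{\cL'}$ and an equivariant cubical map of Davis complexes. It sends crossing hyperplanes to crossing hyperplanes. It keeps the two given hyperplanes distinct, and keeps them disjoint if they are disjoint.

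Hyperplanes for $C_{\cL'}$ correspond to pairs of opposite roots in the integral Tits representation. They cross exactly when the roots are orthogonal. So the congruence subgroup of large odd prime level separates the two images, and it acts without inversions. Pulling back, we see that hyperplanes of $X$ are separable and that a finite-index subgroup of $\G$ acts without inversions. Theorem~\ref{thm:cube} and Lemma~\ref{lem:index} complete the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves and J. Manning. {\em Doc. Math.}, 18:1045--1087, 2013.

\bibitem{BC} M. Baker and D. Cooper. A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds. {\em J. Topol.}, 1(3):603--642, 2008.

\bibitem{BL} H. Bass and A. Lubotzky. Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture. {\em Ann. of Math.}, 151:1151--1173, 2000.

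\bibitem{BF} M. Bestvina and M. Feighn. A combination theorem for negatively curved groups. {\em J. Differential Geom.}, 35(1):85--101, 1992.

\bibitem{Birkes} D. Birkes. Orbits of linear algebraic groups. {\em Ann. of Math.}, 93:459--475, 1971.

\bibitem{Birkhoff} G. Birkhoff. Extensions of Jentzsch's theorem. {\em Trans. Amer. Math. Soc.}, 85:219--227, 1957.

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino. Anosov representations and dominated splittings. {\em J. Eur. Math. Soc.}, 21(11):3343--3414, 2019.

\bibitem{BHC} A. Borel and Harish-Chandra. Arithmetic subgroups of algebraic groups. {\em Ann. of Math.}, 75:485--535, 1962.

\bibitem{Bowditch} B. H. Bowditch. Cut points and canonical splittings of hyperbolic groups. {\em Acta Math.}, 180:145--186, 1998.

\bibitem{CST} R. Canary, M. Stover and K. Tsouvalas. New nonlinear hyperbolic groups. ArXiv:1806.02544, 2018.

\bibitem{Corlette} K. Corlette. Archimedean superrigidity and hyperbolic geometry. {\em Ann. of Math.}, 135:165--182, 1992.

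\bibitem{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel. Combination theorems in convex projective geometry. ArXiv:2407.09439, 2024.

\bibitem{DK1} S. Dey and M. Kapovich. Klein--Maskit combination theorem for Anosov subgroups: free products. {\em Math. Z.}, 305(2):Paper No. 35, 2023.

\bibitem{DK2} S. Dey and M. Kapovich. Klein--Maskit combination theorem for Anosov subgroups: amalgams. ArXiv:2301.02354, 2023.

\bibitem{DKL} S. Dey, M. Kapovich and B. Leeb. A combination theorem for Anosov subgroups. {\em Math. Z.}, 293:551--578, 2019.

\bibitem{DT} S. Dey and K. Tsouvalas. Anosov representations of amalgams. ArXiv:2504.21802, 2025.

\bibitem{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu. Cubulated hyperbolic groups admit Anosov representations. ArXiv:2309.03695, 2023.

\bibitem{DoT} S. Douba and K. Tsouvalas. Matrix entries, unipotents, and linearity of amalgams. ArXiv:2603.23969, 2026.

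\bibitem{GMRS} R. Gitik, M. Mitra, E. Rips and M. Sageev. Widths of subgroups. {\em Trans. Amer. Math. Soc.}, 350:321--329, 1998.

\bibitem{GS} M. Gromov and R. Schoen. Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one. {\em Publ. Math. IH\'ES}, 76:165--246, 1992.

\bibitem{GM} D. Groves and J. F. Manning. Hyperbolic groups acting improperly. {\em Geom. Topol.}, 27:3387--3460, 2023.

\bibitem{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard. Anosov representations and proper actions. {\em Geom. Topol.}, 21:485--584, 2017.

\bibitem{GW} O. Guichard and A. Wienhard. Anosov representations: domains of discontinuity and applications. {\em Invent. Math.}, 190:357--438, 2012.

\bibitem{HW} F. Haglund and D. T. Wise. Special cube complexes. {\em Geom. Funct. Anal.}, 17:1551--1620, 2008.

\bibitem{KLP} M. Kapovich, B. Leeb and J. Porti. A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings. {\em Geom. Topol.}, 22(7):3827--3923, 2018.

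\bibitem{KP} F. Kassel and R. Potrie. Eigenvalue gaps for hyperbolic groups and semigroups. {\em J. Mod. Dyn.}, 18:161--208, 2022.

\bibitem{Labourie} F. Labourie. Anosov flows, surface groups and curves in projective space. {\em Invent. Math.}, 165(1):51--114, 2006.

\bibitem{Maskit} B. Maskit. ``Kleinian groups.'' Springer-Verlag, Berlin, 1988.

\bibitem{Minasyan} A. Minasyan. Separable subsets of GFERF negatively curved groups. {\em J. Algebra}, 304:1090--1100, 2006.

\bibitem{RS} R. W. Richardson and P. J. Slodowy. Minimum vectors for real reductive algebraic groups. {\em J. London Math. Soc.}, 42:409--429, 1990.

\bibitem{Shalen} P. B. Shalen. Linear representations of certain amalgamated products. {\em J. Pure Appl. Algebra}, 15:187--197, 1979.

\bibitem{TT} N. Tholozan and K. Tsouvalas. Linearity and indiscreteness of amalgamated products of hyperbolic groups. ArXiv:2112.05574, 2021.

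\bibitem{Tsouvalas} K. Tsouvalas. Separability of unipotent-free abelian subgroups in linear groups. ArXiv:2504.19995, 2025.

\bibitem{Vinberg} \`E. B. Vinberg. Discrete linear groups generated by reflections. {\em Math. USSR-Izv.}, 5:1083--1119, 1971.

\bibitem{Wise} D. T. Wise. ``The structure of groups with a quasiconvex hierarchy.'' Annals of Mathematics Studies 209, Princeton University Press, 2021.

\end{thebibliography}
\end{document}
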